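\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.55cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rlim}{\overline{\rho}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\Aut}{Aut}
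\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\cost}{cost}

\title[Upper tails for hypergraphs below the hub threshold]{Upper tails for subgraph counts in random hypergraphs below the hub threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the probability that a binomial random $r$-uniform hypergraph contains $1+\delta$ times the expected number of copies of a fixed hypergraph $H$ of maximum degree $\Delta$. For $r\ge3$, sharp logarithmic asymptotics were obtained by Liu and Zhao, by Cook, Dembo and Pham, and by Cook and Nguyen, for particular $H$ and at best for densities $p\gg n^{-1/\Delta}$. We determine the asymptotics for every connected regular $H$ in the whole range $n^{-r/\Delta}\ll p\ll1$, that is, down to the appearance threshold. For arbitrary $H$ we identify the densities at which the speed is $n^rp^\Delta\log(1/p)$, and give a variational formula for the leading constant. We evaluate it for cliques, all tight cycles, balanced complete $r$-partite $r$-graphs and the Fano plane, which has a new phase for $n^{-2/3}\ll p\ll n^{-1/3}$. We also show that, unlike for regular graphs, the na\"ive mean-field approximation can fail for a regular hypergraph far above the Poisson regime.
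\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

The upper tail problem asks how unlikely it is that a random graph or hypergraph has many more copies of a fixed pattern than it should. We first fix the setting.

Let $r\ge2$, and let $H$ be an $r$-uniform hypergraph (an \emph{$r$-graph}) with $v_H$ vertices, none of them isolated, $e_H$ edges and maximum degree $\Delta\ge2$. Let $\emb(H,G)$ be the number of embeddings (injective homomorphisms) of $H$ in $G$. Write $\bG$ for the random $r$-graph on $[n]$ whose edges are present independently with probability $p=p(n)$, and set
\[
X_H:=\emb(H,\bG),\qquad R_H(n,p,\delta):=-\log\P\big(X_H\ge(1+\delta)\E X_H\big).
\]
Throughout the paper
\[
M:=n^rp^\Delta,\qquad L:=\log(1/p).
\]
Following Cook and Nguyen \cite{CoNg}, we look for the constant in
\begin{equation}\label{goal}
\frac{R_H(n,p,\delta)}{ML}\longrightarrow\frac{\rlim_H(\delta)}{r!}.
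\end{equation}

Let $i_H(x):=\sum_Sx^{|S|}$, the sum running over the sets $S$ of vertices of degree $\Delta$ with no two in a common edge, and let $\beta_H(\delta)>0$ solve $i_H(\beta)=1+\delta$. For $r\ge3$ the following cases of \eqref{goal} are known. If $n^{-1/(\Delta+1)}\ll p\ll1$, it holds with $\rlim_H(\delta)=\min\{\delta^{r/v_H},r\beta_H(\delta)\}$ for cliques \cite{LiZh,CDP}, and for balanced complete $r$-partite $r$-graphs and tight cycles with length in $\bigcup_{i\ge2}(i(r-1),ir]$ \cite{CoNg}. Cook and Nguyen also treat certain irregular relatives of the last two families, as well as the Fano plane and the Fano plane minus an edge for $p\gg n^{-1/3}$. One further $3$-graph, with four edges, is treated in \cite{LiZh,CDP}.

All of these results stop at or above $p=n^{-1/\Delta}$. At this density the \emph{hub}, a set of about $np^\Delta$ vertices lying in all possible edges, shrinks to a single vertex. A connected regular $H$, however, already appears in $\bG$ at $p=n^{-r/\Delta}$. Our aim is to cover the range between these two densities.

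The transitions in this range are located by the labelings of Liu and Zhao \cite{LiZh}. A \emph{labeling} is a map $\lambda:V(H)\to[0,1]$ that vanishes at vertices of degree less than $\Delta$ and has sum $0$ or $1$ on each edge. Its \emph{support} is the subgraph formed by the edges with sum $1$. For a nonempty support $F$, put
\[
\theta(F):=\max\{1/\|\lambda\|_\infty:\lambda\text{ has support }F\},\qquad
\theta_H:=\max_F\theta(F),\qquad \theta'_H:=\max_{F\ne H}\theta(F).
\]
If $H$ is connected and regular then $\theta_H=r$. Moreover $1\le\theta'_H\le r-1$, because a support $F\neq H$ has an edge containing a vertex with label $0$. Call $H$ \emph{tightly connected} if any two edges are joined by a sequence of edges in which consecutive edges share $r-1$ vertices.

\begin{theorem}\label{thm:main}
Fix $H$ and $\delta>0$, and assume $p\ll1$.
\begin{enumerate}[(a)]
\item (Regular $r$-graphs). Let $H$ be connected and regular. Put $\mu:=n^{v_H}p^{e_H}/|\Aut(H)|$ and $\Lambda(x):=(1+x)\log(1+x)-x$. If $n^{-r/\Delta}\ll p\ll n^{-\theta_H'/\Delta}$, then
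\begin{equation}\label{regular}
R_H(n,p,\delta)=(1+o(1))\min_{0\le x\le\delta}\Big\{\mu\Lambda(x)+(\delta-x)^{r/v_H}\frac{ML}{r!}\Big\}.
\end{equation}

\item (Cliques, cycles, complete $r$-partite). Let $H$ be regular and tightly connected; this includes cliques, tight cycles of every length $\ell>r$, and $K^{(r)}_{m,\dots,m}$. Then $\theta'_H=1$, and for $p\gg n^{-1/\Delta}$ the limit \eqref{goal} holds with
\[
\rlim_H(\delta)=\min\{\delta^{r/v_H},\,r\beta_H(\delta)\}.
\]
If $H=K_q^{(r)}$ and $np^\Delta\to\kappa\in(0,\infty)$, then \eqref{goal} holds with
\[
\rlim_H(\delta)=\min_{0\le x\le\delta}\Big\{(\delta-x)^{r/q}+\frac r\kappa\,\psi\Big(\frac{\kappa x}q\Big)\Big\},\qquad
\psi(t):=\lfloor t\rfloor+(t-\lfloor t\rfloor)^{\frac{r-1}{q-1}}.
\]

\item (Fano plane). If $H$ is the Fano plane then $\theta'_H=2$, and \eqref{goal} holds with
\[
\rlim_H(\delta)=\begin{cases}
\min\{3\delta/7,\ \delta^{3/7}\}& p\gg n^{-1/3},\\
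\min\{3\sqrt{\delta/7},\ \delta^{3/7}\}& n^{-2/3}\ll p\ll n^{-1/3}.
\end{cases}
\]
For the Fano plane minus an edge, the values in these two ranges are $\min\{3\delta/4,3\sqrt\delta\}$ and $3\sqrt\delta$.\footnote{The expression given in \cite{CoNg} for this $3$-graph is the first of these values divided by $3!$.}

\item (Integral labelings). If every labeling of $H$ is $\{0,1\}$-valued and $p\gg n^{-1/\Delta}$, then \eqref{goal} holds with $\rlim_H(\delta)=r\beta_H(\delta)$. This applies to complete $r$-partite $r$-graphs with a unique smallest part, and to all proper subgraphs of tight cycles with $\Delta=r$.
\end{enumerate}
\end{theorem}

The right side of \eqref{regular} is asymptotic to the cost $\delta^{r/v_H}ML/r!$ of planting a clique when $np^{\Delta/r}\gg(\log n)^{1/(v_H-r)}$. It is asymptotic to the Poisson rate $\mu\Lambda(\delta)$ when $np^{\Delta/r}\ll(\log n)^{1/(v_H-r)}$. In part (c), the term $3\sqrt{\delta/7}$ comes from planting all triples with two vertices in a given small set. This construction occurs in \cite{CoNg}, where it is never optimal. For $n^{-2/3}\ll p\ll n^{-1/3}$ it beats the clique whenever $\delta<(7/9)^7$.

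Theorem \ref{thm:main} rests on a result for all $r$-graphs. Call the sequence $p$ \emph{tame} if $n^ap$ has a limit in $[0,\infty]$ for every real $a$, as happens for $p=cn^{-\alpha}(\log n)^{\gamma}$. We allow $n$ to run through any infinite set of integers. Every sequence has a tame subsequence, so tameness is no real restriction. In Definition \ref{def:template} we introduce a quantity $\rho_H^p(\delta)$, which is an infimum over finite weighted hypergraphs that we call templates.

\begin{theorem}\label{thm:gen}
Fix any $r$-graph $H$ with $\Delta\ge2$, and $\delta>0$. Let $p\ll1$ be tame, with $\log M\gg\log\log n$. Then \eqref{goal} holds with $\rlim_H(\delta)=\rho_H^p(\delta)\in(0,\infty]$. The limit is finite if and only if $p\gtrsim n^{-\theta_H/\Delta}$. If $p\gg n^{-1/\Delta}$, the same limit holds for the event that the homomorphism density $t(H,\bG)$ is at least $(1+\delta)p^{e_H}$.
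\end{theorem}

Together, Theorems \ref{thm:main}(a) and \ref{thm:gen} give the first-order asymptotics of $R_H$ for every connected regular $H$ and all $n^{-r/\Delta}\ll p\ll1$.

The definition of $\rho^p_H$ includes an entropy term, which records that part of a planted structure may be placed in many ways. The term cannot be dropped, even for regular $H$. For $Q=(q_e)\in[0,1]^{\binom{[n]}r}$, let $\bG_Q$ have independent edges with probabilities $q_e$, and set
\[
\Phi_H(n,p,\delta):=\inf\Big\{\sum_eI_p(q_e):\E\emb(H,\bG_Q)\ge(1+\delta)\E X_H\Big\},
\]
where $I_p(q):=q\log\frac qp+(1-q)\log\frac{1-q}{1-p}$. The \emph{na\"ive mean-field} (NMF) approximation is the assertion that $R_H\sim\Phi_H$.

\begin{theorem}\label{thm:NMF}
There is a connected $3$-regular $4$-graph $H$ on $24$ vertices such that, for $p=1/(2n)$ and every sufficiently small fixed $\delta>0$,
\[
R_H(n,p,\delta)\le(1+o(1))\Big(\frac\delta{512}\Big)^{1/3}n\log n,\qquad
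\Phi_H(n,p,\delta)\ge(1+o(1))\Big(\frac\delta{440}\Big)^{1/3}n\log n.
\]
\end{theorem}

\begin{remark}[Homomorphisms]
The results of \cite{CDP,CoNg} are stated for homomorphism counts. By the last assertion of Theorem \ref{thm:gen}, our formulas apply to these counts whenever $p\gg n^{-1/\Delta}$. For cliques and the Fano plane all homomorphisms are injective, so there is no difference at any density. For $K^{(r)}_{m,\dots,m}$ the non-injective homomorphisms dominate once $np^\Delta\to0$, which is why we count embeddings.
\end{remark}

\begin{remark}[What is not proved]
The templates in the definition of $\rho_H^p$ have unbounded size. We make no claim about whether, for general $H$ and $p\gg n^{-1/\Delta}$, the infimum agrees with the finite-dimensional formula conjectured in \cite{LiZh}. For irregular $H$ and $p\ll n^{-\theta_H/\Delta}$, Theorem \ref{thm:gen} shows only that $R_H\gg ML$.
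\end{remark}

\subsection{Background}

The problem was popularized by Janson and Ruci\'nski \cite{JaRu}. Since the work of Chatterjee and Dembo \cite{ChDe}, sharp results have usually been proved in two steps.

\subsubsection{Step 1: reduction to a variational problem}
For hypergraphs, Cook, Dembo and Pham \cite{CDP} proved the NMF approximation in a range that always includes $p\gg n^{-1/(\Delta+1)}$. Much more is known for graphs. Harel, Mousset and Samotij \cite{HMS} and Basak and Basu \cite{BaBa} treated connected regular graphs in both the localized and the Poisson regime. Their results contain the case $r=2$ of Theorem \ref{thm:main}(a) outside the window $\mu\asymp ML$, and the case $r=2$ of the clique formula in (b) is in \cite{HMS}. Irregular graphs were treated for $p\gg n^{-1/\Delta}$ by Basak and Karmakar \cite{BaKa}. Cohen Antonir, Harel, Mousset and Samotij \cite{CHMS} went polynomially further, into a range where the speed is no longer $ML$.

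We use the moment argument of \cite{HMS}, which goes back to Janson, Oleszkiewicz and Ruci\'nski \cite{JOR}. The idea of subtracting an entropy term from the cost of a planted graph is taken from \cite{Cohen,CHMS}. Those papers count the relevant small subgraphs by arguments particular to graphs. We use instead a pointwise stability form of Finner's inequality \cite{Finner}, in the spirit of the entropy arguments of Ellis, Friedgut, Kindler and Yehudayoff \cite{EFKY}. It shows that the useful edges of a small hypergraph split canonically into nearly independent pieces.

\subsubsection{Step 2: solving the variational problem}
For graphs the mean-field problem was solved in \cite{LuZh,BGLZ}, and for the hypergraphs listed above in \cite{LiZh,CoNg}. It is related to the problem of maximizing $\emb(H,G)$ given $e(G)$ \cite{FrKa}. Kuang, Sun, Wang and Zeng \cite{KSWZ} recently expressed the leading constant in that problem through blow-ups of finite hypergraphs whose classes grow at different rates. Our templates are objects of the same kind, and they also generalize the mixed hubs of \cite{LiZh}. The additional features here are the limited supply of vertices and the entropy term. The main new ingredient for Theorem \ref{thm:main}(a) is Proposition \ref{prop:petal}, a strengthening of Finner's bound which shows that near the threshold the entropy term never beats a clique.

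\subsection{Organization of the paper}

Section \ref{sec:prelim} contains Finner's inequality and its stability form. In Section \ref{sec:templates} we define templates and show how to extract one from any $r$-graph with $O(M)$ edges. Theorem \ref{thm:gen} is proved in Section \ref{sec:gen}, Theorem \ref{thm:main}(a) in Section \ref{sec:regular}, the rest of Theorem \ref{thm:main} in Section \ref{sec:examples}, and Theorem \ref{thm:NMF} in Section \ref{sec:NMF}.

\subsection{Notational conventions}

We always assume $p\to0$ and $M\to\infty$; in particular $L=O(\log n)$. We write $a\ll b$, $a\lesssim b$ and $a\asymp b$ for $a=o(b)$, $a=O(b)$ and $a=\Theta(b)$. Implicit constants may depend on $H$ and on other parameters that are fixed as $n\to\infty$. The falling factorial is $(a)_j$.

A subgraph $F\subseteq H$ is a nonempty set of edges together with the vertices they cover. A vertex of $F$ is \emph{full} if $\deg_F(v)=\Delta$. The \emph{atom} of a full vertex is the intersection of its $\Delta$ edges. It consists of full vertices lying in exactly these edges, and has fewer than $r$ elements. Every other vertex is an atom by itself. Thus the atoms partition $V(F)$, and each edge is a union of atoms.

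For an $r$-graph $G$, the number of edges is $e(G)$, and $d_G(S)$ is the number of edges containing $S$. We put
\begin{equation}\label{NF}
N_F:=n^{v_F}p^{e_F}=M^{e_F/\Delta}\prod_{v\in V(F)}n^{1-\deg_F(v)/\Delta},
\end{equation}
and
\[
t_F(G):=\frac{\emb(F,G)}{N_F},\qquad T(G):=\sum_{F\subseteq H}t_F(G).
\]

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Finner's inequality}

We use the following case of the inequality of \cite{Finner}.

\begin{lemma}\label{lem:Finner}
Let $(\Omega_v)_{v\in V}$ be finite sets, and let $\cE$ be a multiset of subsets of $V$ in which each $v$ has degree $\deg(v)\le\Delta$. For functions $f_e\ge0$ on $\prod_{v\in e}\Omega_v$,
\[
\sum_{x\in\prod_v\Omega_v}\prod_{e\in\cE}f_e(x_e)\le\prod_{e\in\cE}\Big(\sum_{x_e}f_e(x_e)^\Delta\Big)^{1/\Delta}\prod_{v\in V}|\Omega_v|^{1-\deg(v)/\Delta}.
\]
\end{lemma}

By \eqref{NF}, it follows that every $r$-graph $G$ on $[n]$ satisfies
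\begin{equation}\label{Finner}
t_F(G)\le\big(r!\,e(G)/M\big)^{e_F/\Delta}.
\end{equation}

\subsection{Stability}\label{sec:stab}

Let $Q\ge2$, and let $G$ be an $r$-graph on $[n]$ with at most $m:=QM$ edges. For a nonempty subset $S$ of an edge put $\pi(S):=d_G(S)/m$. Put $\pi(\emptyset):=1$ and $h(S):=-\log\pi(S)$. The function $h$ is nonnegative and nondecreasing, and equals $\log m$ on edges. Summing over subsets of edges, we have
\begin{equation}\label{mass}
\sum_{x\notin S}\pi(S\cup\{x\})\le r\pi(S),\qquad\sum_{U\supseteq S}\pi(U)\le2^r\pi(S).
\end{equation}
Call an embedding $\phi$ of $F$ in $G$ \emph{$u$-regular} if $|h(\{\phi(z)\})-\log n|\le u$ for each non-full vertex $z$, and
\[
\Big|h(\phi(S))-\sum_{\text{atoms }A}h(\phi(S\cap A))\Big|\le u\qquad\text{whenever }S\subseteq e\in E(F).
\]
For such $\phi$ and any atom $A\subseteq e$,
\begin{equation}\label{split}
\big|h(\phi(A))+h(\phi(e\setminus A))-\log m\big|\le2u.
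\end{equation}

\begin{lemma}\label{lem:stab}
There is a constant $C_0$, independent of $Q$ and $G$, such that for each $F\subseteq H$ all but at most $N_F/Q$ embeddings of $F$ in $G$ are $(C_0\log Q)$-regular.
\end{lemma}

\begin{proof}
Given $\phi$, write $h(v|S):=h(\phi(S\cup\{v\}))-h(\phi(S))$. Fix a linear order on $V(F)$. Attach to each vertex $v$ a list of $\Delta$ numbers: the number $h(v|\{w\in e:w<v\})$ for each edge $e\ni v$, followed by $\Delta-\deg_F(v)$ copies of $\log n$. The terms belonging to one edge add up to $\log m$. By \eqref{NF}, the means of the lists therefore add up to $\log N_F+(e_F/\Delta)\log Q$.

Choose a position in each list, and let $a_v(\phi)$ be the entry in that position. Summing over the images of the vertices from last to first and using \eqref{mass}, we get
\[
\sum_\phi\exp\Big(-\sum_va_v(\phi)\Big)\le r^{v_F}.
\]
So at most $r^{v_F}N_FQ^{-C}$ embeddings have $\sum_va_v(\phi)<\log N_F-C\log Q$. Discard these for every order and every choice of positions. If $C$ is a large constant, at most $N_F/Q$ embeddings are discarded.

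For a remaining $\phi$ and any order, the minima of the lists add up to at least $\log N_F-C\log Q$. Comparing with the means, we see that the entries of each list differ by $O(\log Q)$. Now let $v\in e$ and $S\subseteq e\setminus\{v\}$, and take an order in which $S$ is the set of predecessors of $v$. If $v$ is not full, we get $h(v|S)=\log n+O(\log Q)$. If $v$ is full, we get $h(v|S)=h(v|S\cap e')+O(\log Q)$ for every $e'\ni v$, and we can apply this to the edges at $v$ one after another. In both cases
\[
h(v|S)=h(v|S\cap A)+O(\log Q),
\]
where $A$ is the atom of $v$. Adding the vertices of a subset of $e$ one at a time gives the lemma.
\end{proof}

\subsection{Linear inequalities}

We need Hoffman's error bound \cite{Hoffman}.

\begin{lemma}\label{lem:Hoffman}
For every solvable finite system of linear equations and weak inequalities there is a constant $C$ with the following property. A point that violates each constraint by at most $\eps$ is within distance $C\eps$ of a solution.
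\end{lemma}

\section{Templates and factorizations}\label{sec:templates}

In this section $p$ is tame, so $\theta:=\lim\Delta L/\log n\in[0,r]$ exists. For $1\le t<r$ let
\begin{equation}\label{eta}
\eta_t:=\lim\frac{(\log(n^t/M))_+}{L}=\Delta\Big(1-\frac{r-t}\theta\Big)_+\le\frac{\Delta t}r,
\end{equation}
where $\eta_t=0$ if $\theta=0$. When about $M$ sets of size $t$ are chosen freely, $\eta_tL$ is the entropy per set.

\subsection{Templates}

A \emph{monomial} is a sequence $cn^ap^b$ with $c>0$ and $a,b\in\R$. By tameness, the ratio of two monomials converges in $[0,\infty]$.

\begin{defn}\label{def:template}
A \emph{template} is a finite $r$-graph $\Gamma$ whose vertex set is partitioned into \emph{blocks}, each block $B$ carrying a monomial $s_B$, its \emph{size}. There are three kinds of blocks:
\begin{itemize}
\item \emph{pinned} vertices, with $s_B=1$;
\item \emph{ordinary} vertices, with $s_B\to\infty$, whose sizes add up to at most $(1+o(1))n$;
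\item \emph{petals}: sets $P$ with $n^{|P|}\gg M$ that lie in at least $\Delta$ edges, and such that every edge meeting $P$ consists of $P$ and pinned vertices.
\end{itemize}
For each edge $f$ we require that $w_f:=\lim M^{-1}\prod_{B\subseteq f}s_B$ lie in $(0,\infty)$. For a petal put $w_P:=\lim s_P/M$.

The \emph{blow-up} $\Gamma_n$ has $\lfloor s_B\rfloor$ disjoint copies of each block $B$. Its edges are obtained from the edges $f$ of $\Gamma$ by choosing one copy of each block in $f$. Define
\[
\Vol(\Gamma):=r!\Big(\sum_fw_f-\sum_{\text{petals }P}\eta_{|P|}w_P\Big),\qquad\gain(\Gamma):=\lim_{n\to\infty}T(\Gamma_n),
\]
\[
\rho(\delta)=\rho_H^p(\delta):=\inf\{\Vol(\Gamma):\gain(\Gamma)\ge\delta\}.
\]
\end{defn}

The blow-up may have more than $n$ vertices, on account of the petals. The gain is a finite sum, which we now describe. The \emph{type} of an embedding of $F$ in $\Gamma_n$ is the induced map $V(F)\to V(\Gamma)$. The type determines the partition of $V(F)$ into the preimages $B$ of the copies of blocks, and every edge of $F$ is a union of such parts. Write $s_B$ for the size of the corresponding block, and $\deg_F(B)$ for the common degree of the vertices of $B$. A type that occurs contributes to $t_F(\Gamma_n)$ an amount asymptotic to
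\begin{equation}\label{type}
\frac{\prod_Bs_B}{N_F}=\prod_{e\in E(F)}\Big(\frac1M\prod_{B\subseteq e}s_B\Big)^{1/\Delta}\prod_B\Big(\frac{s_B}{n^{|B|}}\Big)^{1-\deg_F(B)/\Delta}.
\end{equation}
This has a finite limit. The limit is positive exactly when every non-full vertex is sent to an ordinary vertex of size $\asymp n$. We then call the type \emph{leading}.

\begin{example}\label{ex:standard}
Let $1\le j\le r$ with $np^{\Delta/j}\to\infty$, and let $x>0$. Take $a$ ordinary vertices of size $x^{1/j}np^{\Delta/j}/a$ and $a$ ordinary vertices of size $n/a$. The edges are all sets with $j$ vertices of the first sort and $r-j$ of the second. As $a\to\infty$ the volume tends to $\binom rjx$, and each $\{0,1/j\}$-valued labeling with nonempty support $F$ contributes at least $x^{e_F/\Delta}-o(1)$ to the gain. The cases $j=1$ and $j=r$ are the hub and the clique.
\end{example}

\subsection{Factorizations}

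\begin{defn}\label{def:fact}
A \emph{$C$-factorization} of an $r$-graph $G$ on $[n]$ is a partition of each edge into sets, called its \emph{primes}, together with a division of all primes into at most $C$ classes. Class $j$ consists of sets of a common cardinality $t_j$ and has a \emph{scale} $b_j$. We require:
\begin{enumerate}[(F1)]
\item $1\le b_j\le Cn^{t_j}$, and class $j$ has at most $Cb_j$ members;
\item the product of the scales of the primes of any edge lies in $[M/C,CM]$;
\item every prime is either \emph{free}, meaning a singleton of scale at least $n/C$, or a prime of at least $\Delta$ edges.
\end{enumerate}
We put $\cost(G):=e(G)-\sum_P\eta_{|P|}$, the sum running over distinct primes. An embedding $\phi$ of $F$ in $G$ is \emph{compatible} if the primes of the edges $\phi(e)$, $e\in E(F)$, are pairwise equal or disjoint, and each non-full vertex is sent to one of these primes that is free.
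\end{defn}

\begin{lemma}\label{lem:fact}
For all $K,\eps>0$ there is $C$ such that every $r$-graph $G$ on $[n]$ with at most $KM$ edges has a $C$-factorized subgraph $G'$ with the following property. For each $F\subseteq H$, all but at most $\eps N_F$ embeddings of $F$ in $G$ are compatible embeddings in $G'$.
\end{lemma}

\begin{proof}
Use the notation of Section \ref{sec:stab} with $Q=\max\{K,2,2/\eps\}$. By Lemma \ref{lem:Finner} we can fix $\eps'>0$ so small that any given set of $3\eps'm$ edges is used by at most $\eps N_F/2$ embeddings of $F$. We shall delete three sets of at most $\eps'm$ edges. Fix $u\ge C_0\log Q$ with $8^re^{-u}\le\eps'$.

\emph{First deletion.} Delete each edge that has subsets $S,U$ with
\[
h(S)+h(U)<h(S\cup U)+h(S\cap U)-u.
\]
By \eqref{mass}, the number of these edges is at most
\[
me^{-u}\sum_I\sum_{S,U\supseteq I}\frac{\pi(S)\pi(U)}{\pi(I)}\le8^re^{-u}m.
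\]
For disjoint sets put $\iota(S,U):=h(S)+h(U)-h(S\cup U)$. Inside a surviving edge we have $\iota\ge-u$, and $\iota(S',U')\le\iota(S,U)+2u$ whenever $S'\subseteq S$ and $U'\subseteq U$.

\emph{Second deletion.} An edge contains $3^r$ ordered pairs of disjoint sets. Hence there is $g=3u\cdot4^i$, with $0\le i\le3^r/\eps'$, such that at most $\eps'm$ edges contain a pair with $\iota(S,U)\in(g,4g]$. Delete these edges, and write $S\perp U$ if $\iota(S,U)\le g$. For disjoint subsets of a surviving edge:
\begin{enumerate}[(i)]
\item if $S\perp U$, $S'\subseteq S$ and $U'\subseteq U$, then $S'\perp U'$;
\item if $S\perp U$ and $(S\cup U)\perp W$, then $S\perp(U\cup W)$.
\end{enumerate}
Indeed, in each case the relevant value of $\iota$ is at most $4g$, and hence at most $g$. For (ii) this follows from $\iota(S,U\cup W)=\iota(S,U)+\iota(S\cup U,W)-\iota(U,W)$.

Let $Y$ be a subset of a surviving edge. Call $S\subseteq Y$ a \emph{factor} of $Y$ if $S\perp(Y\setminus S)$. If $S$ and $S'$ are factors of $Y$, then $S\cap S'$ is a factor of $S$ by (i), and every factor of $S$ is a factor of $Y$ by (ii). So the factors of $Y$ form a Boolean algebra. Its minimal nonempty members partition $Y$, and we call them the primes of $Y$. Moreover,
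\begin{equation}\label{intrinsic}
\text{if $S$ is a factor of $Y$, the primes of $Y$ inside $S$ are the primes of $S$.}
\end{equation}
Splitting off the primes of a surviving edge $f$ one at a time gives
\begin{equation}\label{primesum}
\Big|\sum_{P\text{ prime of }f}h(P)-\log m\Big|\le rg.
\end{equation}

\emph{Third deletion.} Classify the nonempty subsets $S$ of edges by the pair $(|S|,\lfloor h(S)\rfloor)$, and give this class the scale $e^{\lfloor h(S)\rfloor}$. Call a class \emph{light} if its total $\pi$-mass is less than $\gamma$. By \eqref{primesum}, an edge with primes $P_1,\dots,P_l$ satisfies $1\le me^{rg}\prod_i\pi(P_i)$. Also, given $P_2,\dots,P_l$, there are at most $2rg+2$ possible classes for $P_1$. So the number of surviving edges with a prime in a light class is at most
\[
me^{rg}\,r2^{r^2}(2rg+2)\gamma.
\]
This is at most $\eps'm$ for a small constant $\gamma$. Delete these edges too.

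Let $G'$ be the union of the images of all $u$-regular embeddings of subgraphs $F$ that use no deleted edge. By Lemma \ref{lem:stab} we lose at most $\eps N_F$ embeddings of $F$. Let $\phi$ be one of those retained. By \eqref{split}, the image of an atom $A$ is a factor of $\phi(e)$ for every $e\supseteq A$. By \eqref{intrinsic}, all these edges split $\phi(A)$ into the same primes. If $z$ is not full, then $\{\phi(z)\}$ is a prime of scale at least $ne^{-u-1}$. Hence $\phi$ is compatible and (F3) holds, once $C$ is large.

At most $2^r/\gamma$ classes are not light. Such a class has at most $2^re\,b_j$ members by \eqref{mass}, and it satisfies $n^{t_j}/b_j\ge\gamma$. This gives (F1), and (F2) follows from \eqref{primesum}.
\end{proof}

\begin{cor}\label{cor:support}
Suppose $G_n$ are $r$-graphs on $[n]$ with $O(M)$ edges and $t_F(G_n)\not\to0$. Then $F$ is the support of a labeling, and $p\gtrsim n^{-\theta(F)/\Delta}$.
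\end{cor}

\begin{proof}
By Lemma \ref{lem:fact}, for infinitely many $n$ there is a compatible embedding $\phi$ of $F$ in an $O(1)$-factorized graph. If $\phi(v)$ lies in a prime of class $j$, put $\lambda_v:=\log(n^{t_j}/b_j)/(t_j\Delta L)$. Put $\lambda_v:=0$ outside $V(F)$. By (F1), (F2) and compatibility, $\lambda$ satisfies the linear conditions for a labeling with support $F$ up to errors $O(1/L)$. Also $\lambda_v\le\log n/(\Delta L)$. Passing to a limit shows that $F$ is a support. Lemma \ref{lem:Hoffman} then gives $1/\theta(F)\le(\log n+O(1))/(\Delta L)$. So the bound on $p$ holds along a subsequence, and by tameness along the whole sequence.
\end{proof}

\subsection{The variational problem}

\begin{lemma}\label{lem:rho}
If $p\ll n^{-\theta_H/\Delta}$ then $\rho(\delta)=\infty$ for all $\delta>0$. Otherwise $\rho$ is positive, finite, subadditive and continuous on $(0,\infty)$. If $F$ has a leading type in some template, then $F$ is a support and $p\gtrsim n^{-\theta(F)/\Delta}$.
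\end{lemma}

\begin{proof}
Given a template, turn each vertex of each petal $P$ into an ordinary vertex of size $s_P^{1/|P|}=o(n)$. This preserves the weights $w_f$ and the contributions \eqref{type} of all leading types. After the ordinary sizes are multiplied by $1-o(1)$, the blow-up fits in $[n]$. Corollary \ref{cor:support} now gives the last assertion, and hence the first. By \eqref{eta} we have $\Vol(\Gamma)\ge(r-1)!\sum_fw_f$, so \eqref{Finner} gives positivity.

Suppose $p\gtrsim n^{-\theta_H/\Delta}$, and let $\lambda$ be a labeling with $\|\lambda\|_\infty=1/\theta_H$ and support $F$. Give each vertex $v$ of $F$ the size $np^{\Delta\lambda_v}/v_H\gtrsim1$, and pin it if this size is bounded. This is a template in which the identity is a leading type. Multiplying its unpinned sizes by a small constant makes the volume small and leaves the gain positive. So $\rho(\delta)\to0$ as $\delta\to0$.

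Next take two templates. We may assume that their vertices of size $\asymp n$ have sizes $a_in$ and $a'_jn$ respectively. Adding isolated vertices, we may assume $\sum_ia_i=\sum_ja'_j=1$. Replace both sets of vertices by vertices $(i,j)$ of size $a_ia'_jn$, and keep all other blocks separate. Let $(i,j)$ play the role of $i$ in the edges of the first template, and the role of $j$ in those of the second. Since $M\ll n^r$, every edge contains one of the other blocks, so no edge arises twice. The volumes add, and the gain is at least the sum of the gains. Thus $\rho$ is subadditive. As it is nondecreasing and tends to $0$ at $0$, it is finite and continuous.
\end{proof}

\begin{prop}\label{prop:extract}
Let $K,\delta>0$ and $x<\rho(\delta)$. There is $C$ such that, for all large $n$, every $r$-graph $G$ on $[n]$ with $e(G)\le KM$ and $T(G)\ge\delta$ has a $C$-factorized subgraph of cost at least $xM/r!$.
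\end{prop}

\begin{proof}
By Lemma \ref{lem:rho} there are $\delta''<\delta'<\delta$ with $\rho(\delta'')>x$. Take $C$ from Lemma \ref{lem:fact} with $\eps=2^{-e_H}(\delta-\delta')$. If the proposition fails, then along a subsequence there are $C$-factorized graphs $G_n$ with at most $KM$ edges and cost less than $xM/r!$, whose compatible embeddings contribute at least $\delta'$ to $T(G_n)$. We shall turn one of them into a template.

The \emph{shape} of an edge is the multiset of the classes of its primes. Pass to a further subsequence along which the number of classes, the $t_j$, the set of free classes and the set of shapes are constant, and along which $b_j$ and $b_j/M$ converge in $[0,\infty]$.

\emph{Replacing the scales by monomials.} Let $\cK$ be the cone of vectors $(\xi,\ell,(y_j))$ that satisfy
\[
\xi,\ell\ge0,\qquad 0\le y_j\le t_j\xi,\qquad\sum_{j\in\text{shape}}y_j=r\xi-\Delta\ell\quad\text{for each shape},
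\]
together with $y_j=0$ if $b_j$ is bounded and $y_j=\xi$ if class $j$ is free. By (F1), (F2) and Lemma \ref{lem:Hoffman}, the point $(\log n,L,(\log b_j))$ is within $O(1)$ of $\cK$. The projection of $\cK$ to the $(\xi,\ell)$-quadrant is generated by at most two linearly independent vectors. Lifting these to $\cK$, we get linear forms $y_j(\xi,\ell)$ that lift the whole projection into $\cK$.

Let $\sigma_j:=\exp y_j(\log n,L)$. These monomials satisfy $1\lesssim\sigma_j\lesssim n^{t_j}$, and $\prod_{j\in\text{shape}}\sigma_j\asymp M$ for each shape. Also $\sigma_j\asymp1$ if $b_j$ is bounded, and $\sigma_j\asymp n$ if class $j$ is free. By tameness these relations hold along the whole original sequence. If $\sigma_j\asymp1$ or $\sigma_j\asymp n^{t_j}$, replace $\sigma_j$ by $1$ or $n^{t_j}$, respectively.

\emph{The template.} Fix a large $n_0$ in the subsequence, and put $\nu_j:=\sigma_j(n)/\sigma_j(n_0)$, a monomial in $n$ and $p$. Begin with the vertex set $[n_0]$, all of whose vertices are ordinary of size $n/n_0$. To each prime $P$ of $G_{n_0}$, of class $j$ say, associate a set $\widehat P$ as follows. If $\sigma_j=n^{t_j}$, let $\widehat P:=P$. Otherwise let $\widehat P$ be a new copy of $P$, disjoint from everything else, and:
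\begin{itemize}
\item if $\sigma_j=1$, pin its vertices;
\item if $b_j\asymp M$, make it a petal of size $\nu_j$;
\item in the remaining case, make its vertices ordinary of size $\nu_j^{1/t_j}=o(n)$.
\end{itemize}
For each edge $f$ of $G_{n_0}$, the union of the sets $\widehat P$ over the primes of $f$ is an edge of $\Gamma$.

If $b_j\asymp M$, then by (F2) all other classes in a shape containing $j$ have bounded scale. Hence they are pinned, and $\sigma_j\asymp M$. Together with (F3), this shows that the petals satisfy Definition \ref{def:template}. For each shape, $M^{-1}\prod_j\sigma_j$ has a positive finite limit. So $\Gamma$ is a template with
\[
w_f=\frac{1+o(1)}{M(n_0)}\qquad\text{uniformly in }f,
\]
where $o(1)$ now refers to $n_0\to\infty$.

Consider a class whose primes did not become petals. Either $b_j\ll M$, and it has $o(M(n_0))$ members, or $M\asymp n^{t_j}$, and $\eta_{t_j}=0$. Therefore
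\[
\Vol(\Gamma)=r!\cost(G_{n_0})/M(n_0)+o(1)\le x+o(1).
\]
A compatible embedding $\phi$ of $F$ lifts to an embedding in $\Gamma$, by sending $\phi^{-1}(P)$ to $\widehat P$ for each prime $P$ of its edges. Distinct embeddings have distinct lifts. By \eqref{type} and \eqref{NF}, each lift is a type that contributes $(1+o(1))/N_F(n_0)$ to the gain. So $\gain(\Gamma)\ge\delta'-o(1)$. For large $n_0$ this contradicts $\rho(\delta'')>x$.
\end{proof}

\section{General $r$-graphs}\label{sec:gen}

We continue to assume that $p$ is tame.

\subsection{Proof of Theorem \ref{thm:gen}, upper bound}

This half needs only $M\to\infty$.

\begin{prop}\label{prop:plant}
We have $\limsup R_H(n,p,\delta)/(ML)\le\rho(\delta)/r!$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rho} it suffices to prove the bound $\Vol(\Gamma)/r!$ for each template with $\gain(\Gamma)>\delta$. Fix a small $\gamma>0$, and multiply the ordinary sizes by $1-\gamma$. This does not increase the volume, and it changes the gain by $O(\gamma)$. Place the copies of the pinned and ordinary vertices in $[n]$. From the remaining vertices reserve disjoint sets $V_P$ with $|V_P|\asymp n$, one for each petal.

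We may assume $\bG\supseteq\bG_1\cup\bG_2$, where $\bG_1$ and $\bG_2$ are independent binomial $r$-graphs of densities $\gamma p$ and $p_2:=(1-\gamma)p$. Call a $|P|$-subset of $V_P$ \emph{successful} if its union with $f\setminus P$ is an edge of $\bG_1$ for each of the $d_P$ edges $f\supseteq P$ of $\Gamma$. Let $\cE$ be the event that $\bG_1$ contains all edges of $\Gamma_n$ that avoid the petals, and that each $V_P$ has exactly $\lfloor s_P\rfloor$ successful subsets.

The number of successful subsets of $V_P$ is binomial, with $N\asymp n^{|P|}$ trials and success probability $q=(\gamma p)^{d_P}$. Here $Nq\lesssim n^{r-1}p^\Delta\ll M$. So it equals $b=\lfloor s_P\rfloor$ with probability at least
\[
(N/b)^bq^b(1-q)^N=\exp\big(-(d_P-\eta_{|P|})w_PML-o(ML)\big).
\]
The conditions defining $\cE$ concern disjoint sets of edges. Hence
\[
\P(\cE)\ge\exp\big(-(\Vol(\Gamma)/r!+o(1))ML\big).
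\]

Given $\cE$, the successful subsets of $V_P$ form a uniformly random family. Match them at random with the copies of $P$. This gives a homomorphism $\Gamma_n\to\bG_1$ that is injective on the edge set, so distinct embeddings of $F$ in $\Gamma_n$ give distinct homomorphisms to $\bG_1$. Each of these is injective with probability $1-o(1)$, since boundedly many random $|P|$-subsets of $V_P$ are disjoint with that probability. Thus $\E[T(\bG_1)\mid\cE]\ge\gain(\Gamma)-o(1)$. Summing over injections $\phi:V(H)\to[n]$ and expanding the product,
\[
\E[X_H\mid\bG_1]\ge\sum_\phi\prod_{e\in E(H)}\big(p_2+(1-p_2)1_{\phi(e)\in\bG_1}\big)\ge(1-O(\gamma))N_H\big(1+T(\bG_1)\big).
\]
For small $\gamma$ we get $\E[X_H\mid\cE]\ge(1+\delta+c)N_H$ with $c>0$ fixed. Since $X_H\le n^{v_H}$ and $\E X_H\le N_H$, the upper tail event has conditional probability at least $cp^{e_H}=e^{-o(ML)}$.
\end{proof}

\subsection{Reduction to subgraphs with $O(M)$ edges}

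In the next proposition we require only that all degrees of $H$ be at most $\Delta$, and we allow isolated vertices. Section \ref{sec:prelim} applies verbatim in this generality.

\begin{prop}\label{prop:reduce}
Assume $\log M\gg\log\log n$. For every $K_0$ there is $K$ such that, for all fixed $0<\delta'<\delta$ and all large $n$,
\[
\P\big(X_H\ge(1+\delta)\E X_H\big)\le e^{-K_0ML}+\P\big(\exists\,G\subseteq\bG:\ e(G)\le KM,\ T(G)\ge\delta'\big).
\]
\end{prop}

\begin{proof}
\emph{Seeds.} This step is the moment argument of \cite{HMS}. Fix $\delta''\in(\delta',\delta)$. Call $G_0$ a \emph{seed} if $e(G_0)\le ML^2$ and $T(G_0)\ge\delta''$. For any $G_0$,
\[
\E[X_H\mid G_0\subseteq\bG]\le\sum_\phi\prod_{e\in E(H)}\big(p+1_{\phi(e)\in G_0}\big)\le N_H(1+T(G_0)).
\]
Let $\ell=\lfloor ML^2/e_H\rfloor$, and expand $X_H^\ell$ as a sum over sequences of $\ell$ embeddings. If $\bG$ contains no seed, then the only sequences that contribute are those in which no initial segment has a seed as its union. Summing over the embeddings from last to first gives
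\[
\E\big[X_H^\ell1_{\text{no seed}}\big]\le\big((1+\delta'')N_H\big)^\ell.
\]
By Markov's inequality, the upper tail event occurs without a seed with probability $e^{-\Omega(ML^2)}$.

For a seed $G_0$, use the notation of Section \ref{sec:stab} with $Q=L^2$ and $u=C_0\log Q$. Let $G$ be the union of the images of all $u$-regular embeddings of subgraphs of $H$ in $G_0$. By Lemma \ref{lem:stab}, $T(G)\ge\delta'$. It remains to bound the probability that $e(G)>KM$ for some seed $G_0\subseteq\bG$.

\emph{Records.} Call a set $S$ with $1\le|S|<r$ \emph{heavy} if $h(S)\le\log m-4\log L$. There are at most $2^rM/L^2$ heavy sets. The \emph{record} of $G_0$ is the set of pairs $(S,\lfloor h(S)\rfloor)$ with $S$ heavy. There are at most $n^r=Mp^{-\Delta}$ possible pairs, so there are $e^{O(M/L)}$ possible records.

Let $Z$ be the set of vertices $x$ with $\lfloor h(\{x\})\rfloor\le2u+4\log L$. Then $|Z|\le L^{O(1)}$. Since $\log m\gg\log L$, the record determines $Z$. It also determines the family $\cC$ consisting of the following $r$-sets:
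\begin{itemize}
\item unions of two heavy sets $S,S'$ with $\lfloor h(S)\rfloor+\lfloor h(S')\rfloor\le\log m+2u$;
\item subsets of $Z$;
\item if $n\le me^u$, sets with exactly one vertex outside $Z$.
\end{itemize}
A pair $S,S'$ as above has $me^{2u+2}\pi(S)\pi(S')\ge1$. So \eqref{mass} gives $|\cC|\le ML^{O(1)}$.

For $P$ disjoint from $Z$ with $1\le|P|<r$, let $D_P$ be the number of edges $f$ of $\bG$ with $f\setminus Z=P$. Put $Y:=\sum_PD_P1_{D_P\ge\Delta}$. We claim that if $G_0\subseteq\bG$, then
\begin{equation}\label{container}
e(G)\le|\cC\cap E(\bG)|+Y.
\end{equation}
Let $f=\phi(e)$ with $\phi$ a $u$-regular embedding, and let $A\subseteq e$ be an atom maximizing $h(\phi(A))$. Then $h(\phi(A))\ge(\log m-u)/r$, so $\phi(e\setminus A)$ is heavy by \eqref{split}. If $\phi(A)$ is also heavy, then $f\in\cC$. If it is not, \eqref{split} shows that $\phi(e'\setminus A)\subseteq Z$ for every edge $e'\supseteq A$. When $A$ is a non-full vertex, we have $\log n\le h(\phi(A))+u\le\log m+u$, and again $f\in\cC$. When $A$ consists of full vertices, either $f\subseteq Z$ or $D_{f\setminus Z}\ge\Delta$. This proves \eqref{container}.

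\emph{Probability bounds.} Fix a record. Then
\[
\P\big(|\cC\cap E(\bG)|\ge KM/2\big)\le\big(L^{O(1)}p\big)^{KM/2}\le e^{-KML/4}.
\]
The $D_P$ are independent binomial variables with at most $|Z|^r$ trials. Since $p^{-\Delta}\le n^r$,
\[
\E e^{LY/(2r)}\le\prod_P\Big(1+\sum_{j\ge\Delta}\big(|Z|^rp^{1-1/(2r)}\big)^j\Big)\le\exp\big(L^{O(1)}Mn^{-1/2}\big)=e^{o(M)}.
\]
Hence $\P(Y\ge KM/2)\le e^{-KML/(4r)+o(M)}$. A union bound over records finishes the proof, with $K=8rK_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}, lower bound}

Let $0<x<\rho(\delta)$. By Lemma \ref{lem:rho} there is $\delta'<\delta$ with $x<\rho(\delta')$. By Propositions \ref{prop:reduce} and \ref{prop:extract}, it suffices to show for each fixed $C$ that
\begin{equation}\label{union}
\P\big(\bG\text{ has a $C$-factorized subgraph of cost at least }xM/r!\big)\le e^{-(x/r!-o(1))ML}.
\end{equation}
Fix the number of edges, the number of classes, the $t_j$, the set of shapes, and the numbers $a_j=O(M)$ of primes in the classes. There are $M^{O(1)}$ ways to do this. By \eqref{eta}, the number of ways to choose the primes is at most
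\[
\prod_j\binom{n^{t_j}}{a_j}\le\prod_j\Big(\frac{n^{t_j}}M\Big)^{a_j}\Big(\frac{eM}{a_j}\Big)^{a_j}\le\exp\Big(L\sum_ja_j\eta_{t_j}+o(ML)\Big).
\]
By (F1) and (F2), only $O(M)$ unions of primes have one of the given shapes. So the edges can be chosen in $e^{O(M)}$ ways. Each resulting graph $G$ is present with probability $e^{-e(G)L}$, and \eqref{union} follows. Together with Proposition \ref{prop:plant} and Lemma \ref{lem:rho}, this proves the theorem for embeddings.

Now let $np^\Delta\to\infty$. A non-injective homomorphism is determined by its partition of $V(H)$ into fibres and by its restriction to a set $U\subsetneq V(H)$ of representatives. That restriction is an embedding of the induced subgraph $H[U]$, and
\[
\E X_{H[U]}\le n^{|U|}p^{e_H-\Delta(v_H-|U|)}\ll N_H.
\]
If $H[U]$ has no edges then $X_{H[U]}$ is constant. Otherwise apply Proposition \ref{prop:reduce} to $H[U]$. As $K$ does not depend on $\delta'$, the bound \eqref{Finner} shows that the last event in that proposition is empty when $\delta'$ is large. Hence $-\log\P(X_{H[U]}\ge\eps N_H)\gg ML$ for each $\eps>0$. The assertion about $t(H,\bG)$ now follows from the continuity of $\rho$. \qed

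\section{Regular $r$-graphs}\label{sec:regular}

In this section $H$ is connected and $\Delta$-regular. We write $k:=v_H/r=e_H/\Delta>1$, so that $N_H=M^k$.

\subsection{A strengthening of Finner's bound}

Lemma \ref{lem:Finner} gives $\emb(H,G)\le(r!\,e(G))^k$. We show that this remains true when each petal is given the largest discount permitted by \eqref{eta}.

\begin{prop}\label{prop:petal}
Let $G$ be an $r$-graph, and let $Z\subseteq V(G)$ contain no edge. Let $\cP$ be a family of disjoint nonempty subsets of $V(G)\setminus Z$. Suppose that each $P\in\cP$ lies in $d_P\ge\Delta$ edges, and that every edge meeting $P$ is the union of $P$ and a subset of $Z$. Then
\[
\emb(H,G)\le\Big(r!\,e(G)-(r-1)!\,\Delta\sum_{P\in\cP}|P|\Big)^k.
\]
\end{prop}

\begin{proof}
We refer to the members of $\cP$ as petals. For $0\le j<r$, let $m_j$ be $j!(r-j)!$ times the number of edges that contain no petal and have exactly $j$ vertices in $Z$. Put
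\[
m_r=W:=(r-1)!\sum_{P\in\cP}(rd_P-\Delta|P|).
\]
The asserted bound is $(\sum_j\binom rjm_j)^k$. For $\sigma\subseteq V(H)$, let $N(\sigma)$ be the number of embeddings under which $\sigma$ is the preimage of $Z\cup\bigcup\cP$. It suffices to prove
\begin{equation}\label{sigma}
N(\sigma)\le\prod_{e\in E(H)}m_{|e\cap\sigma|}^{1/\Delta},
\end{equation}
for we can then sum over $\sigma$ using Lemma \ref{lem:Finner} with $\Omega_v=\{0,1\}$.

Let $E_\sigma$ be the set of edges inside $\sigma$. Since $Z$ contains no edge, these are exactly the edges whose image contains a petal. If $\phi(v)\in P$, then the images of all edges at $v$ contain $P$, so $P$ lies in the image of the atom of $v$. Call an atom \emph{active} if its image contains a petal. Each edge of $E_\sigma$ contains exactly one active atom, and the other edges contain none. If $A\subseteq e$ is active, the number of possibilities for $\phi|_e$ is at most
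\[
\sum_Pd_P\,(|A|)_{|P|}\,(r-|P|)!\le\frac{|A|}{r-1}\,(r-1)!\sum_P(r-|P|)d_P\le\frac{|A|}{r-1}W.
\]
By Lemma \ref{lem:Finner}, the number of embeddings counted by $N(\sigma)$ that have a given set $\tau$ of active atoms is at most
\begin{equation}\label{tau}
\prod_{A\in\tau}\frac{|A|}{r-1}\cdot\prod_{e\in E(H)}m_{|e\cap\sigma|}^{1/\Delta}.
\end{equation}
The \emph{star} of a vertex is the set of edges containing it. An \emph{exact cover} of $E\subseteq E(H)$ is a set of vertices whose stars partition $E$. We have $|\tau|=|E_\sigma|/\Delta$, and choosing one vertex from each atom of $\tau$ gives an exact cover of $E_\sigma$. So $\sum_\tau\prod_{A\in\tau}|A|$ is at most the number of exact covers of $E_\sigma$.

\emph{Case 1: $\sigma\ne V(H)$.} Let $\emptyset\ne E\subsetneq E(H)$. As $H$ is connected, some edge of $E$ has a vertex whose star is not contained in $E$. That edge can be covered in at most $r-1$ ways. By induction, $E$ has at most $(r-1)^{|E|/\Delta}$ exact covers. Summing \eqref{tau} over $\tau$ gives \eqref{sigma}.

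\emph{Case 2: $\sigma=V(H)$.} We may assume that $k$ is an integer, so $k\ge2$. The preceding argument now loses a factor $r/(r-1)$, which we must recover. Build an exact cover $S$ of $E(H)$ in $k$ steps. Call a vertex \emph{available} if none of its edges has been covered. At each step use a fixed rule to select an uncovered edge with the fewest available vertices, and add one of these vertices to $S$. There are $r$ options at the first step and at most $r-1$ at each later step. If $D(S)$ is the product of the numbers of options, then $\sum_S1/D(S)\le1$.

Suppose we can improve \eqref{tau} by a factor $\gamma_\tau\le1$. Writing $\tau(S)$ for the set of atoms of the vertices of $S$, we then have
\[
N(\sigma)\le W^k\sum_S\gamma_{\tau(S)}(r-1)^{-k}.
\]
So it is enough to achieve $\gamma_{\tau(S)}D(S)\le(r-1)^k$ for every $S$. If some step has at most $r-2$ options, this needs no improvement, because $r(r-2)\le(r-1)^2$. Assume then that at every step each uncovered edge has at most one unavailable vertex. We show that $\gamma_\tau=(r-1)/r$ is admissible for $\tau=\tau(S)$.

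First, $\tau$ has an atom of cardinality $r-1$. Indeed, at the last step the available vertices are exactly those of the last atom. If $r=2$ or $\Delta=2$, then $\tau$ has at least two such atoms. This is clear for $r=2$. For $\Delta=2$, a vertex outside the atoms of $\tau$ lies in two edges that are covered at different steps, and it is the only unavailable vertex of the later edge when that edge is covered. Hence $\sum_{A\in\tau}(r-|A|)\le2(k-1)$, and at least two terms of the sum equal $1$.

Let $A\in\tau$ with $|A|=r-1$. The edges at $A$ are $A\cup\{w_i\}$ for distinct vertices $w_1,\dots,w_\Delta$. Fix $\phi|_A$, with image $B$. There are then at most $(d_G(B))_\Delta$ possibilities for $(\phi(w_1),\dots,\phi(w_\Delta))$. Apply Lemma \ref{lem:Finner} to the remaining vertices, with the $\Delta$ edges at $A$ replaced by the single set $\{w_1,\dots,w_\Delta\}$, and then sum over $\phi|_A$. The factor $W$ that $A$ contributes to \eqref{tau} is replaced by
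\[
(r-1)!\sum_P\sum_{\substack{B\supseteq P\\|B|=r-1}}(d_G(B))_\Delta^{1/\Delta}\le(r-1)!\sum_P(r-|P|)(d_P)_\Delta^{1/\Delta}\le\zeta W,
\qquad\zeta:=\sup_{d\ge\Delta}\frac{(r-1)(d)_\Delta^{1/\Delta}}{rd-\Delta}.
\]
The first inequality uses $d_G(B)\le d_P$, the identity $\sum_Bd_G(B)=(r-|P|)d_P$, and the monotonicity of $(d)_\Delta^{1/\Delta}/d$. The second holds because $(r-t)/(rd-\Delta t)$ is nonincreasing in $t$. The same replacement can be made for two such atoms at once, since no edge meets both.

It remains to bound $\zeta$. Let $y=\Delta/d\in(0,1]$. If $\Delta\ge3$, the AM--GM inequality gives $(d)_\Delta^{1/\Delta}\le d(1-y/3)$. So $\zeta\le(r-1)/r$ when $r,\Delta\ge3$, and one atom suffices. For all $\Delta\ge2$ we have $(d)_\Delta^{2/\Delta}\le d^2(1-y/2)$. Moreover
\[
(r-y)^2-r(r-1)(1-y/2)=r(1-y)+y^2+r(r-3)y/2\ge0,
\]
where for $r=2$ the middle expression equals $(1-y)(2-y)$. Hence $\zeta^2\le(r-1)/r$ in all cases, and two atoms suffice when $r=2$ or $\Delta=2$.
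\end{proof}

\begin{cor}\label{cor:clique}
If $p$ is tame and $n^{-r/\Delta}\ll p\ll n^{-\theta'_H/\Delta}$, then $\rho(\delta)=\delta^{1/k}$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:rho}, only $F=H$ contributes to the gain of a template. Apply Proposition \ref{prop:petal} to $\Gamma_n$, with $Z$ the set of pinned vertices. This set contains no edge because $M\to\infty$. By \eqref{eta} we get $\gain(\Gamma)\le\Vol(\Gamma)^k$. Example \ref{ex:standard} with $j=r$ gives the matching bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a), upper bound}

Write $\Psi(\delta)$ for the minimum in \eqref{regular}. Then $\Psi(\delta)\asymp\min\{\mu,ML\}$, and $\Psi(\delta)\sim\delta^{1/k}ML/r!$ if $\mu\gg ML$. It suffices to argue along subsequences, so let $p$ be tame. If $\log M\gg\log\log n$, both bounds in \eqref{regular} follow from Theorem \ref{thm:gen} and Corollary \ref{cor:clique}. For the rest of the section we may therefore assume
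\begin{equation}\label{polylog}
M\le(\log n)^{O(1)},\qquad\text{so that}\quad L\sim\tfrac r\Delta\log n\quad\text{and}\quad\eta_t=\Delta t/r.
\end{equation}
We may also assume that $\mu/(ML)$ has a limit $c\in[0,\infty]$.

If $c=\infty$, the upper bound is Proposition \ref{prop:plant}. Otherwise there is a fixed $x\in[0,\delta]$ that asymptotically attains $\Psi(\delta)$; when $c=0$ we take $x=\delta$. If $x<\delta$, require a given set of $\lceil((\delta-x)N_H)^{1/v_H}\rceil+v_H$ vertices to span a clique. This produces at least $(\delta-x)N_H$ embeddings, and has probability $\exp(-(1+o(1))(\delta-x)^{1/k}ML/r!)$. It remains to show that the other vertices span at least $y:=\lceil(1+x)\mu\rceil$ copies of $H$ with probability at least $e^{-\mu\Lambda(x)-o(\mu)}$.

The expected number of sets of $y$ vertex-disjoint copies on these vertices is $(1-o(1))\mu^y/y!$. Condition on the presence of one such set. As $H$ is connected, every other possible copy needs at least one further edge. Also, \eqref{NF} gives $N_F\ge n^{1/\Delta}$ for $F\ne H$. The conditional expected number of other copies is therefore at most
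\[
\mu+\sum_{F\ne H}(yv_H)^{v_F}N_H/N_F=\mu+o(1).
\]
By Harris's inequality, none of them is present with probability at least $e^{-(1+o(1))\mu}$. The resulting events, one for each set of $y$ copies, are disjoint. Their total probability is at least $e^{-(1+o(1))\mu}\mu^y/y!=e^{-\mu\Lambda(x)-o(\mu)}$. \qed

\subsection{Proof of Theorem \ref{thm:main}(a), lower bound}

We keep assumption \eqref{polylog}. A \emph{cluster graph} is the union $J$ of a family of copies of $H$, each of which shares a vertex with another member of the family. Its \emph{excess} is
\[
s(J):=\sum_{x\in V(J)}(d_J(x)-\Delta)=re(J)-\Delta|V(J)|.
\]
We claim that $e(J)=O(s(J))$. Each copy in the family contains a vertex of degree greater than $\Delta$, since otherwise it would be a component of $J$. At most $(\Delta+1)s(J)$ edges contain such a vertex. Every other edge is joined to one of these by a path of at most $e_H$ edges through vertices of degree $\Delta$. This proves the claim.

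Let $Y$ be the number of copies of $H$ in $\bG$ that meet no other copy, and let $J^*$ be the union of the remaining copies. Then
\[
X_H/N_H=Y/\mu+t_H(J^*).
\]
For fixed $y>0$ we have
\begin{equation}\label{excess}
t_H(J^*)\ge y\quad\Longrightarrow\quad s(J^*)\ge(y^{1/k}-o(1))M/(r-1)!\,.
\end{equation}
To see this, we may assume $e(J^*)=O(M)$ by the claim. Proposition \ref{prop:extract} and Corollary \ref{cor:clique} then give a factorized subgraph $G\subseteq J^*$, without isolated vertices, of cost at least $(y^{1/k}-o(1))M/r!$. Its primes cover $V(G)$, so $s(J^*)\ge re(G)-\Delta|V(G)|\ge r\cost(G)$.

Fix $z>0$. We can build $J^*$ through a sequence of cluster graphs, adding one or two copies at a time. So if $s(J^*)\ge zM$, then $J^*$ contains a cluster graph $J$ with $s(J)=zM+O(1)$. If $J$ has $a$ vertices and $b$ edges, then $a,b=O(M)$ and $n^ap^b=n^{-s(J)/\Delta}M^{b/\Delta}$. There are at most $n^aa^{rb}$ such graphs. By \eqref{polylog},
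\[
\sum_Jp^{e(J)}\le\exp\big(-(z/r-o(1))ML\big).
\]
The copies counted by $Y$ are disjoint from each other and from $J$. Hence, for every $j$,
\[
\E\big[(Y)_j1_{s(J^*)\ge zM}\big]\le\mu^j\sum_Jp^{e(J)},\qquad\E(Y)_j\le\mu^j.
\]
For $x>0$ and $j=\lfloor x\mu\rfloor$, comparison with an integral gives $((1+x)\mu)_j\ge\mu^je^{\mu\Lambda(x)-1}$. By Markov's inequality and \eqref{excess},
\begin{equation}\label{joint}
-\log\P\big(Y\ge(1+x)\mu,\ t_H(J^*)\ge y\big)\ge(1-o(1))\Big(\mu\Lambda(x)+y^{1/k}\frac{ML}{r!}\Big).
\end{equation}
This also holds for $y=0$. It holds for $x=0$ with the condition on $Y$ omitted.

Let $\eps=\delta/N$ for a large integer $N$. On the upper tail event, let $i\le N$ be the largest positive integer with $Y\ge(1+i\eps)\mu$, or $i=0$ if there is none. For large $n$ we then have $t_H(J^*)\ge(\delta-(i+2)\eps)_+$. Applying \eqref{joint} for each $i$ gives $R_H\ge(1-o(1))\Psi(\delta-2\eps)$. Finally, $\Lambda(ax)\le a^2\Lambda(x)$ for $a\ge1$, so $\Psi(\delta-2\eps)\ge(1-2/N)^2\Psi(\delta)$. Let $N\to\infty$. \qed

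\section{Tightly connected $r$-graphs and the Fano plane}\label{sec:examples}

In parts (b)--(d) of Theorem \ref{thm:main} we have $M\gtrsim n$. Passing to tame subsequences and using Theorem \ref{thm:gen}, we need only compute $\rho$.

Petals play no role here. If $p\gtrsim n^{-1/\Delta}$, then $M\gtrsim n^{r-1}$ and there are none. In part (c) a petal must have two vertices. A leading type using it would require two vertices of $H$ to lie in three common edges, which is impossible. Deleting the petals and their edges therefore preserves the gain and does not increase the volume.

So let $\Gamma$ be a template without petals. Give each non-isolated vertex $i$ the label
\[
\lambda_i:=\lim\frac{\log(n/s_i)}{\Delta L}\in[0,1].
\]
The labels on each edge add up to $1$, and we call their multiset the \emph{pattern} of the edge. A leading type of $F$ pulls the labels back to a labeling of $H$ with support $F$. Define $x_j$ by letting $\binom rjx_j$ be the sum of $r!\,w_f$ over the edges whose pattern consists of $j$ labels $1/j$ and $r-j$ zeros. Then $\Gamma_n$ has $(x_j+o(1))M$ ordered edges with these labels in any prescribed order. Lemma \ref{lem:Finner} shows that
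\begin{equation}\label{labelbound}
\text{a $\{0,1/j\}$-valued labeling with support $F$ contributes at most $x_j^{e_F/\Delta}$ to $\gain(\Gamma)$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}(b,d)}

Let $H$ be regular and tightly connected. If a labeling takes integer values on an edge, it does so on each edge sharing $r-1$ vertices with that edge, and hence everywhere. So every labeling is either the indicator of a set counted by $i_H$, or has support $H$ and no edge of pattern $(1,0,\dots,0)$. In particular $\theta'_H=1$.

Put $y:=\Vol(\Gamma)-rx_1$. By Lemma \ref{lem:Finner}, applied to the edges whose pattern is not $(1,0,\dots,0)$, the labelings of the second kind contribute at most $y^{v_H/r}$ in total. By \eqref{labelbound} and convexity,
\[
\gain(\Gamma)\le y^{v_H/r}+i_H(x_1)-1\le\max\big\{\Vol(\Gamma)^{v_H/r},\ i_H(\Vol(\Gamma)/r)-1\big\}.
\]
Hence $\rho(\delta)\ge\min\{\delta^{r/v_H},r\beta_H(\delta)\}$. For $p\gg n^{-1/\Delta}$, Example \ref{ex:standard} gives equality.

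Next let $H=K_q^{(r)}$ and $np^\Delta\to\kappa$. Every monomial is now of the order of a power of $n$, so the vertices of label $1$ are pinned. Let such a vertex $i$ lie in $(y_i+o(1))n^{r-1}/(r-1)!$ edges of $\Gamma_n$. Then $0\le y_i\le1$ and $x_1=\sum_iy_i/\kappa$. The nonzero integral labelings are the indicators of the $q$ vertices of $H$, and their supports have $N_F\sim\kappa n^{q-1}$. By Lemma \ref{lem:Finner}, the link of $i$ contains at most $(y_i^{(q-1)/(r-1)}+o(1))n^{q-1}$ embeddings of $K_{q-1}^{(r-1)}$. So
\[
\Vol(\Gamma)=y+\frac r\kappa\sum_iy_i,\qquad\gain(\Gamma)\le y^{q/r}+\frac q\kappa\sum_iy_i^{(q-1)/(r-1)}.
\]
By convexity, the least value of $\sum_iy_i$ subject to $\sum_iy_i^{(q-1)/(r-1)}\ge t$ is $\psi(t)$. This gives the lower bound on $\rho$. For the upper bound, take $a\to\infty$ ordinary vertices of size $n/a$. Add $\lfloor t\rfloor$ pinned vertices with complete links, and one whose link is complete on a fraction $(t-\lfloor t\rfloor)^{1/(q-1)}+O(1/a)$ of the ordinary vertices. This shows that $\rho(x)\le(r/\kappa)\psi(\kappa x/q)$. Combine it with a clique, using the subadditivity of $\rho$.

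In part (d), \eqref{labelbound} gives $\gain(\Gamma)\le i_H(\Vol(\Gamma)/r)-1$, and the hub attains this in the limit. In a complete $r$-partite $r$-graph with a unique smallest part, each edge has exactly one vertex of degree $\Delta$, so all labelings are integral. A labeling of a proper subgraph of a tight cycle with $\Delta=r$ extends by zero to a labeling of the cycle. The extension vanishes on a missing edge, and so is integral. \qed

\subsection{Proof of Theorem \ref{thm:main}(c)}

We first recover the list of labelings given in \cite{CoNg}. Suppose all seven lines have sum $1$. Adding the three lines through a point $v$ gives $2\lambda_v+\sum_w\lambda_w=3$, so $\lambda\equiv1/3$. Suppose instead that some line has sum $0$. Any two of the other four points lie on a line meeting it, so their labels add up to $0$ or $1$. These four labels are therefore all $1/2$, or else all but at most one vanish. Thus the nonzero labelings are the seven point indicators, seven $\{0,1/2\}$-valued labelings with six edges in their support, and the constant $1/3$. In particular $\theta'_H=2$.

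By \eqref{labelbound},
\[
\Vol(\Gamma)\ge3x_1+3x_2+x_3,\qquad\gain(\Gamma)\le7x_1+7x_2^2+x_3^{7/3}.
\]
If $p\ll n^{-1/3}$, the term $7x_1$ is absent by Lemma \ref{lem:rho}. By convexity and Example \ref{ex:standard}, $\rho(\delta)$ is the minimum of $3\delta/7$, $3\sqrt{\delta/7}$ and $\delta^{3/7}$ when $p\gg n^{-1/3}$. It is the minimum of the last two when $n^{-2/3}\ll p\ll n^{-1/3}$. In the first range the middle term can be dropped, since it is at least $3\delta/7$ for $\delta\le7$ and at least $\delta^{3/7}$ for $\delta\ge7$.

If a line is deleted, the remaining labelings are those that vanish on it. The bound on the gain becomes $4x_1+x_2^2$, and the same argument applies. \qed

\section{Failure of the mean-field approximation}\label{sec:NMF}

Let $H_0$ be the $4$-graph whose vertex set consists of two triples $U,W$ and two further vertices $z,z'$, and whose five edges are
\[
W\cup\{z\},\qquad W\cup\{z'\},\qquad U\cup\{w\}\quad(w\in W).
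\]
Let $H_1\subseteq H_0$ consist of the three edges containing $U$. Form $H$ from three disjoint copies of $H_0$ by adding the \emph{connecting} edges $\{z_i,z_i',z_j,z_j'\}$ for $1\le i<j\le3$. Then $H$ is connected and $3$-regular. For $p=1/(2n)$ we have
\[
M=n/8,\qquad L\sim\log n,\qquad\eta_3=2,\qquad N_{H_0}=n^3/32,\qquad N_{H_1}=n^3/8.
\]

\subsection{Proof of Theorem \ref{thm:NMF}, upper bound on $R_H$}

Let $0<x\le1$. Make $H_0$, with $z'$ and its edge removed, into a template as follows. Pin the vertices of $W$, let $z$ be ordinary of size $2xn/3$, and let $U$ be a petal of size $xn/3$. Then
\[
\Vol(\Gamma)\frac M{4!}=\frac{2xn}3+(3-\eta_3)\frac{xn}3=xn.
\]
Each of the three copies of $H_0$ in $H$ has at least $(36-o(1))(2xn/3)^2(xn/3)$ embeddings in $\Gamma_n$. So $\gain(\Gamma)\ge512x^3$, and Proposition \ref{prop:plant} gives the bound. \qed

\subsection{Proof of Theorem \ref{thm:NMF}, lower bound on $\Phi_H$}

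We first show that every $4$-graph $G$ on $[n]$ with $b=xn$ edges, where $x\le1$, satisfies
\begin{equation}\label{fixedplant}
T(G)\le432x^3+O(x^6)+o(1).
\end{equation}
By Corollary \ref{cor:support}, we need only consider supports of labelings with $\|\lambda\|_\infty\le1/3$. Each edge of such a support has at least three vertices with positive label, and all edges at these vertices are again in the support. It follows that the support meets each copy of $H_0$ in nothing, in $H_1$, or in all of $H_0$. It also follows that a support containing a connecting edge contains all three, and then equals $H$.

Write $d=d_G$. Triples $S$ with $d(S)\le n^{2/3}$ contribute $o(n^2)$ to $\sum_Sd(S)^2$. There are $O(n^{1/3})$ other triples, and any two of them lie in at most one common edge. So their degrees add up to at most $b+o(n)$. If $W$ is mapped onto $S$, there are at most $(b-d(S))/3$ choices for the image of $U$, since each choice needs its own three edges meeting $S$ in one vertex. Therefore
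\[
\emb(H_0,G)\le12\sum_Sd(S)^2\big(b-d(S)\big)\le3b^3+o(n^3),\qquad
\emb(H_1,G)\le6\sum_Sd(S)^3\le6b^3+o(n^3).
\]
Thus $t_{H_0}(G)+t_{H_1}(G)\le144x^3+o(1)$. Disjoint unions of two or three such pieces contribute $O(x^6)+o(1)$, and $t_H(G)=O(x^6)$ by \eqref{Finner}. This proves \eqref{fixedplant}.

Now let $Q$ be admissible for $\Phi_H$. We may assume that $I:=\sum_eI_p(q_e)=O(ML)$. Fix $\eps\in(0,1)$ and put
\[
f_e:=q_e1_{q_e\ge p^\eps},\qquad g_e:=(q_e-p)_+1_{q_e<p^\eps},
\]
so that $q_e\le p+f_e+g_e$. From $I_p(q)\ge q\log(q/p)-q$ we get $\sum_ef_e\le I/((1-\eps)L-1)=O(M)$. From $I_p(q)\ge2(q-p)^2$ we get $\sum_eg_e^3\le p^\eps I=o(M)$. Expand $\E\emb(H,\bG_Q)$ using $q_e\le p+f_e+g_e$. By Lemma \ref{lem:Finner}, the terms involving $g$ contribute $o(N_H)$. Hence $\E T(\bG_f)\ge\delta-o(1)$.

The graph $\bG_f$ has at most $\sum_ef_e+n^{2/3}$ edges except with probability $n^{-\omega(1)}$, while $T\le n^{O(1)}$ always. So some $G$ with at most this many edges has $T(G)\ge\delta-o(1)$. For small $\delta$, the bound \eqref{fixedplant} forces $e(G)\ge((\delta/440)^{1/3}-o(1))n$. Therefore
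\[
I\ge(1-\eps-o(1))(\delta/440)^{1/3}n\log n.
\]
Letting $\eps\to0$ completes the proof. \qed

\end{document}
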